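\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\id}{id}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}

\title{An $F$-finite pure subring of a regular ring has finite
$F$-representation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $B$ be a reduced Noetherian ring of prime characteristic and $A$ a
cyclically pure subring. We show that $A$ has finite $F$-representation type
if $B$ has it and is essentially of finite type over $A$, or if $B$ is regular
and $A$ is $F$-finite. Neither a grading nor module-finiteness is required.
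\end{abstract}

Throughout, rings are commutative of prime characteristic $p$, except for rings
of operators, and $q$ stands for $p^e$.
A subring $A$ of $B$ is \emph{pure} if $A\to B$ stays injective after tensoring
with any $A$-module, and \emph{cyclically pure} if $IB\cap A=I$ for every ideal
$I$ of $A$.
For an $A$-module $M$, we write $F^e_*M$ for $M$ with $a\in A$ acting as $a^q$,
and $\add M$ for the class of direct summands of finite direct sums of copies
of $M$.
We call $A$ \emph{$F$-finite} if it is Noetherian and $F_*A$ is a finite
$A$-module.
An $F$-finite ring $A$ has \emph{finite $F$-representation type}, or FFRT, if
there is a finite $A$-module $M$ with $F^e_*A\in\add M$ for all $e\geq0$.
For a complete local ring this is the condition of Smith and Van den Bergh
\cite{SV}: only finitely many indecomposable modules occur as summands of the
$F^e_*A$.
For other rings, our definition amounts to this condition on the completed
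local rings (Lemma~\ref{local.lem}).

Many properties pass from a ring to its pure subrings.
Finite generation does, by a theorem of Hashimoto \cite{Hashimoto}, and so does
strong $F$-regularity for $F$-finite rings \cite{HH}.
In characteristic zero, the same holds for rational singularities
\cite{Boutot} and for singularities of klt type \cite{Zhuang}, \cite{AA}.
For FFRT, descent to a direct summand was proved in \cite[\S3.1]{SV} when the
extension is module-finite, and when it is an inclusion of graded rings.
As far as we know, it has remained open whether one can do without both
assumptions, even for a subalgebra of a polynomial ring.

Our main result is as follows.

\begin{Theorem}\label{main.thm}
Let $B$ be a reduced Noetherian ring and $A$ a cyclically pure subring of $B$.
Assume one of the following.
\begin{itemize}
\item[\rm(a)] $B$ has FFRT and is essentially of finite type over $A$.
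\item[\rm(b)] $A$ is $F$-finite, and $B$ is either regular, or strongly
$F$-regular with FFRT.
\end{itemize}
Then $A$ is $F$-finite and has FFRT.
\end{Theorem}

Case (a) applies to every pure subalgebra of a reduced affine algebra with
FFRT. In case (b), no finiteness is imposed on $A\to B$ or on its residue field
extensions.
We do not know whether (b) remains true for all $B$ with FFRT.

Smith and Van den Bergh used their graded result to show that a graded direct
summand of a polynomial ring over a perfect field has a simple ring of
differential operators. This was their answer, in characteristic $p$, to a
question of Levasseur and Stafford.
Some consequences of FFRT were later obtained for all direct summands of regular
rings by other means \cite{AHN}.
Theorem~\ref{main.thm} gives the following.

\begin{Corollary}\label{main.cor}
Let $A$ be an $F$-finite domain which is a pure subring of a regular ring.
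\begin{itemize}
\item[\rm(1)] The ring $D(A)=\bigcup_e\End_{A^q}(A)$ of differential operators
is simple.
\item[\rm(2)] If $(A,\m)$ is local, then its $F$-signature and the Hilbert--Kunz
multiplicities of its $\m$-primary ideals are rational.
\end{itemize}
\end{Corollary}

The proof of the theorem starts from the idea of \cite{Hashimoto}: a blow-up
makes $A\to B$ flat, contraction of ideals makes the result faithfully flat, and
finiteness then descends. This gives the $F$-finiteness of $A$ in (a).
To bound the summands of $F^e_*A$, we use that $p^{-1}$-linear maps contract
degrees, as in the work of Anderson \cite{Anderson} and Blickle \cite{Blickle}.
In (b) there are no degrees, and we bound orders of vanishing in local
cohomology instead. The use of the Artin--Rees lemma there is in the spirit of
Lyubeznik's treatment of roots of $F$-modules \cite{Lyubeznik}.

We quote two results. The first is the flattening theorem
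\cite[Premi\`ere partie, 5.2.2]{RG}, combined with generic flatness.

\begin{Theorem}[Raynaud--Gruson]\label{flat.thm}
Let $A$ be a Noetherian domain and $B_0$ an $A$-algebra of finite type.
For some nonzero ideal $I$ of $A$, the morphism
$\Proj B_0[IB_0t]\to\Proj A[It]$ is flat.
\end{Theorem}

The second combines \cite[Theorem~2.5]{Kunz} with \cite[(1.4), (1.7)]{Hochster}.

\begin{Theorem}[Kunz, Hochster]\label{cyclic.thm}
An $F$-finite ring is excellent. If a reduced excellent ring is a cyclically
pure subring of a ring $B$, then it is a pure subring of $B$.
\end{Theorem}

An $F$-finite reduced ring $A$ is \emph{strongly $F$-regular} if, for each $c$
outside its minimal primes, the map $A\to F^e_*A$ sending $1$ to $c$ splits for
some $e$. We use the standard facts about this notion \cite[\S3]{HH}. It can be
tested on the local rings, is preserved by completion, and holds for $F$-finite
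regular rings. A strongly $F$-regular local ring is a Cohen--Macaulay domain.
We also use that a pure injection of finite modules over a Noetherian ring
splits.

\begin{Lemma}\label{local.lem}
For an $F$-finite ring $A$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] $A$ has FFRT.
\item[\rm(ii)] For each maximal ideal $\m$, the modules $F^e_*\widehat{A_\m}$,
$e\geq0$, have only finitely many indecomposable summands up to isomorphism.
\item[\rm(iii)] There is a finite $A$-module $M$ which has $A$ as a direct
summand and satisfies $F_*M\in\add M$.
\end{itemize}
\end{Lemma}

\begin{proof}
On finite modules, $F_*$ commutes with localization and completion.
So (i) implies (ii) by the Krull--Schmidt theorem. Clearly (iii) implies (i).

Assume (ii). For finite modules $N$ and $M$, we have $N\in\add M$ if and only if
the composition map
\[
\Hom_A(M,N)\otimes_A\Hom_A(N,M)\to\End_A(N)
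\]
is surjective. Its cokernel is finite and commutes with flat base change.
Put $G_e=\bigoplus_{i=0}^eF^i_*A$, and let $Z_e\subset\Spec A$ be the support of
this cokernel for $N=F^{e+1}_*A$ and $M=G_e$.
Applying $F_*$ over each local ring, we see that $Z_{e+1}\subset Z_e$.
By (ii), no maximal ideal lies in all the closed sets $Z_e$.
Hence some $Z_e$ is empty, and $M=G_e$ satisfies (iii).
\end{proof}

We fix some notation. Let $M$ be a finite $B$-module with $F_*M\in\add M$, and
choose a split injection
\[
\kappa=(\kappa_1,\dots,\kappa_N)\colon F_*M\to M^N.
\]
Each $\kappa_j$ is an additive map $M\to M$ with $\kappa_j(b^pu)=b\kappa_j(u)$.
For a word $w=(j_1,\dots,j_e)$, put $\kappa_w=\kappa_{j_1}\cdots\kappa_{j_e}$.
By induction on $e$, the words of length $e$ define a split injection of
$B$-modules
\[
\kappa^{(e)}=(\kappa_w)_w\colon F^e_*M\to M^{N^e}.
\]

\begin{Lemma}\label{finite.lem}
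Let $B$ be $F$-finite and essentially of finite type over a cyclically pure
subring $A$. Then $A$ is $F$-finite.
\end{Lemma}

\begin{proof}
Every ideal of $A$ is contracted from $B$, so $A$ is Noetherian.
It has a finite filtration with quotients $A/P$, $P$ prime, and $F_*$ is exact.
Each $A/P\to B/PB$ satisfies the hypotheses. So we may assume that $A$ is a
domain.

Write $B$ as a localization of an $A$-algebra $B_0$ of finite type, and take $I$
as in Theorem~\ref{flat.thm}. Then
\[
\Phi\colon\Proj B[IBt]\to X:=\Proj A[It]
\]
is flat. We check that it is surjective, following \cite{Hashimoto}.
Let $P=\bigoplus P_nt^n$ be a point of $X$.
Its extension to $B[IBt]$ is $\bigoplus P_nBt^n$, which contracts to $P$ by
cyclic purity. Hence some prime of $B[IBt]$ lies over $P$.
The homogeneous elements of that prime generate a prime which still lies over
$P$, and which does not contain $It$ because $P$ does not.

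Let $A'=A[I/x]$, $0\neq x\in I$, be a chart of $X$.
Its inverse image is the spectrum of $B'=B[I/x]$.
This ring is $F$-finite, and is faithfully flat and essentially of finite type
over $A'$. The ring $T=F_*A'\otimes_{A'}B'$ is essentially of finite type over
$F_*A'$, so it is Noetherian. Consider the homomorphism
\[
\theta\colon T\to F_*B',\qquad a\otimes b\mapsto ab^p.
\]
We have $z^p=1\otimes\theta(z)$ for $z\in T$, so $J=\ker\theta$ is nilpotent.
The $B'$-module $T/J$ is finite, being contained in $F_*B'$, and each
$J^i/J^{i+1}$ is finite over $T/J$. Thus $T$ is finite over $B'$.
By faithful flatness, $F_*A'$ is finite over $A'$.

Therefore $F_*\mathcal O_X$ is coherent. As $X$ is proper over $A$, the
$A$-module $\Gamma(X,F_*\mathcal O_X)$ is finite. It contains $F_*A$.
\end{proof}

The next two lemmas are for case (b). The first produces retractions whose
modulus of continuity grows only linearly in $q$.

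\begin{Lemma}\label{retract.lem}
Let $(A,\m)\to(B,\n)$ be a local homomorphism of $F$-finite complete local
rings, where $A$ is Cohen--Macaulay with canonical module $\omega$.
Let $M$ be a finite $B$-module with $F_*M\in\add M$, and
$\iota\colon\omega\to M$ a pure injection of $A$-modules.
Then there is an integer $C\geq1$ such that, for every $e$, some $A$-linear map
$\rho_e\colon M\to\omega$ satisfies
\[
\rho_e\iota=\id,\qquad \rho_e\bigl((\n^C)^{[q]}M\bigr)\subset\m^{[q]}\omega.
\]
\end{Lemma}

\begin{proof}
Let $x_1,\dots,x_d$ be a system of parameters of $A$, and put $x=x_1\cdots x_d$.
Put $H=H^d_\m(M)$. For $n\geq1$, let $H_n\subset H$ be the finite $B$-submodule
of \v Cech classes $[u/x^n]$ with $u\in M$.
The module $E=H^d_\m(\omega)$ is the injective hull of $A/\m$, and a generator
of its socle has the form $[u_0/x]$ with $u_0\in\omega$.
Since $H^d_\m(-)=H^d_\m(A)\otimes_A-$ and $\iota$ is pure, the element
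$\eta=[\iota(u_0)/x]\in H_1$ is nonzero.

The split injection $\kappa$ induces a $B$-linear injection $F_*H\to H^N$. Its
components are given by
\begin{equation}\label{cech.eq}
\kappa_j[u/x^{pn}]=[\kappa_j(u)/x^n].
\end{equation}
As $H_1\subset H_p$, it restricts to an injection $F_*H_1\to H_1^N$ of finite
$B$-modules. Let $c$ be an Artin--Rees number of this injection with respect to
$\n$. By Krull's intersection theorem, we can choose $C>2c$ with
$\eta\notin\n^CH_1$.

Suppose that $z\in H_1$ satisfies $\kappa_j(z)\in\n^CH_1$ for all $j$.
Then $z\in\n^{C-c}F_*H_1$, that is,
\[
z\in(\n^{C-c})^{[p]}H_1\subset\n^{p(C-c)}H_1\subset\n^CH_1.
\]
By induction, for every $e$ there is therefore a word $w$ of length $e$ with
$\kappa_w(\eta)\notin\n^CH_1$.
On the other hand, (\ref{cech.eq}) shows that $\kappa_w$ maps $(\n^C)^{[q]}H_q$
into $\n^CH_1$. Hence
\[
\eta\notin(\n^C)^{[q]}H_q\qquad\text{for all }e.
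\]

Since $E$ is an injective cogenerator, some $A$-linear map
$\lambda\colon H\to E$ kills $(\n^C)^{[q]}H_q$ but not $\eta$.
For every $A$-module $L$, the natural map
\[
\Hom_A(L,\omega)\to\Hom_A(H^d_\m(L),E)
\]
is bijective. Indeed, this is local duality for $L=A$, and both functors are
left exact and turn direct sums into products.
So $\lambda$ is induced by some $\rho\colon M\to\omega$.
The element $\rho\iota\in\End_A(\omega)=A$ does not kill the socle of $E$, so it
is a unit.
For $u\in(\n^C)^{[q]}M$, we have $[\rho(u)/x^q]=\lambda[u/x^q]=0$.
As $\omega$ is maximal Cohen--Macaulay, this means that
$\rho(u)\in(x_1^q,\dots,x_d^q)\omega$.
Take $\rho_e=(\rho\iota)^{-1}\rho$.
\end{proof}

\begin{Lemma}\label{count.lem}
Let $(A,\m)\to(B,\n)$ be a local homomorphism of Noetherian local rings with $A$
complete. Let $M$ be a finite $B$-module and $C\geq1$.
Let $X_1,\dots,X_s$ be pairwise non-isomorphic indecomposable finite
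$A$-modules. Assume that there are $A$-linear maps $\iota_j\colon X_j\to M$ and
$r_j\colon M\to X_j$ with
\[
r_j\iota_j=\id,\qquad r_j(\n^CM)\subset\m X_j.
\]
Then $s\leq\length_B(M/\n^CM)$.
\end{Lemma}

\begin{proof}
Put $X=\bigoplus X_j$ and $\Lambda=\End_A(X)$, and let $J$ be the Jacobson
radical of $\Lambda$.
The rings $\End_A(X_j)$ are local, so every map $X_i\to X_j$ with $i\neq j$
belongs to $J$.
Choose $g_j\in X_j\setminus\m X_j$, and a coefficient field $K$ of $B/\n^C$.
It suffices to show that the $\iota_j(g_j)$ are linearly independent over $K$ in
$M/\n^CM$.

If they are not, there are a nonempty set $S$ of indices and units $b_i$ of $B$
such that
\[
\sum_{i\in S}b_i\,\iota_i(g_i)\in\n^CM.
\]
For $j\in S$, multiply this relation by $b_j^{-1}$ and apply $r_j$.
Multiplication by an element of $B$ is $A$-linear, so we get
\[
g_j\in\sum_{i\in S}Jg_i+\m X.
\]
Thus the $\Lambda$-submodule $V$ of $X/\m X$ generated by the $g_j$, $j\in S$,
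satisfies $V=JV$. Nakayama's lemma gives $V=0$, against the choice of the $g_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}]
The ring $A$ is $F$-finite, by Lemma~\ref{finite.lem} in case (a) and by
assumption in case (b). It is reduced, so $A\to B$ is pure by
Theorem~\ref{cyclic.thm}. It follows that $F^e_*A\to F^e_*B$ is a pure injection
of $F^e_*A$-modules, and hence of $A$-modules.

Consider case (a). Take a $B$-module $M$ as in Lemma~\ref{local.lem}(iii), and
$\kappa$ as above.
Let $m_1,\dots,m_s$ generate $M$, with $m_1$ the image of $1$ under a split
injection $B\to M$.
We look for a finite $A$-submodule $L$ of $M$ which contains $m_1$ and is stable
under every $\kappa_j$.

Let $B_0\subset B$ be a finitely generated $A$-subalgebra of which $B$ is a
localization, and put $M_0=\sum B_0m_i$.
Since $B_0$ is $F$-finite, each $\kappa_j(M_0)$ is a finite $B_0$-module.
So there is $v\in B_0$, invertible in $B$, with $\kappa_j(M_0)\subset v^{-1}M_0$
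for all $j$.
Then $M_0[1/v]$ is stable under the $\kappa_j$, because
$\kappa_j(v^{-pn}u)=v^{-n}\kappa_j(u)$.

Write $B_0[1/v]=A[y_1,\dots,y_r]$, and put
\[
L_n=\sum_i\sum_{|\beta|\leq n}Ay^\beta m_i.
\]
These are finite $A$-modules whose union is $M_0[1/v]$.
Let $a_1,\dots,a_h$ generate $A$ over $A^p$.
Choose $c\geq0$ such that $L_c$ contains the finitely many elements
$\kappa_j(a_ly^\alpha m_i)$ in which all entries of $\alpha$ are less than $p$.
Given $a\in A$ and $\beta$, write $a=\sum_lf_l^pa_l$ and $\beta=p\gamma+\alpha$
with such an $\alpha$. Then
\[
\kappa_j(ay^\beta m_i)=\sum_lf_l\,y^\gamma\kappa_j(a_ly^\alpha m_i)
\in L_{|\gamma|+c}.
\]
Hence $\kappa_j(L_n)\subset L_{\lfloor n/p\rfloor+c}$, and $L=L_{2c}$ has the
required properties.

Now the composite
\[
F^e_*A\to F^e_*B\to F^e_*M\xrightarrow{\ \kappa^{(e)}\ }M^{N^e}
\]
is a pure injection of $A$-modules.
It sends $a$ to $(\kappa_w(am_1))_w$, so it factors through $L^{N^e}$.
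The resulting map $F^e_*A\to L^{N^e}$ is a pure injection of finite
$A$-modules, and therefore splits.
Thus $F^e_*A\in\add L$ for all $e$, which proves (a).

Consider case (b). Let $\m$ be a maximal ideal of $A$, and $E$ the injective
hull of $A/\m$.
An algebra over $A_\m$ is pure if and only if the socle of $E$ survives after
tensoring with it \cite[Proposition~6.11]{HR}, and likewise over
$\widehat{A_\m}$.
Let $Q$ be a prime of $B$ in the support of the image of this socle in
$E\otimes_AB$.
Then $Q$ lies over $\m$, and $\widehat{A_\m}\to\widehat{B_Q}$ is pure.
If $B$ is regular, then $\widehat{B_Q}=K[[z_1,\dots,z_n]]$, and we replace $K$
by its perfect closure. This is a faithfully flat extension, and makes the ring
$F$-finite with $F_*$ of it free.
By Lemma~\ref{local.lem}, we may thus assume that $(A,\m)\to(B,\n)$ is a pure
local homomorphism of $F$-finite complete local rings, and that $B$ is strongly
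$F$-regular with FFRT.

For $0\neq c\in A$ and suitable $e$, the map $A\to F^e_*B$ sending $1$ to $c$ is
pure, and it factors through $F^e_*A$. So $A$ is strongly $F$-regular, and in
particular a Cohen--Macaulay domain.
Identify its canonical module $\omega$ with an ideal, and take
$0\neq c\in\omega$.
For some $e_0$, the map $A\to F^{e_0}_*\omega$ sending $1$ to $c$ splits,
because its composite with $F^{e_0}_*\omega\subset F^{e_0}_*A$ does.
Applying $\Hom_A(-,\omega)$ and using
$\Hom_A(F^{e_0}_*\omega,\omega)\cong F^{e_0}_*A$, we find that $\omega$ is a
direct summand of $F^{e_0}_*A$ (compare \cite{Sannai}).

Take a $B$-module $M$ as in Lemma~\ref{local.lem}(iii).
Replacing it by a finite sum of copies, we may assume that $F^{e_0}_*B$ is a
direct summand of $M$. Then
\[
\iota\colon\omega\to F^{e_0}_*A\to F^{e_0}_*B\to M
\]
is pure. Let $C$ and $\rho_e$ be as in Lemma~\ref{retract.lem}, and let $\tau_e$
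be a $B$-linear left inverse of $\kappa^{(e)}$. The identity of $F^e_*\omega$
factors as
\[
F^e_*\omega\xrightarrow{\ \kappa^{(e)}\circ F^e_*\iota\ }M^{N^e}
\xrightarrow{\ F^e_*\rho_e\circ\tau_e\ }F^e_*\omega.
\]
The second map sends $\n^CM^{N^e}$ into $\m F^e_*\omega$, since
$\n^CF^e_*M=F^e_*((\n^C)^{[q]}M)$ and $\m F^e_*\omega=F^e_*(\m^{[q]}\omega)$.

Let $X$ be an indecomposable summand of $F^e_*\omega$.
By the factorization above, $\id_X$ is a finite sum $\sum_wr_w\iota_w$, where
$\iota_w\colon X\to M$ and $r_w\colon M\to X$ are $A$-linear and
$r_w(\n^CM)\subset\m X$.
As $\End_A(X)$ is local, some $r_w\iota_w$ is an automorphism. After changing
$\iota_w$, we may assume that it is the identity.
The integer $C$ does not depend on $e$.
So by Lemma~\ref{count.lem}, the modules $F^e_*\omega$, $e\geq0$, have together
at most $\length_B(M/\n^CM)$ indecomposable summands up to isomorphism.
Finally, $F^e_*A$ is a direct summand of $F^{e+e_0}_*\omega$.
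Hence $A$ has FFRT.
\end{proof}

The corollary now follows by the arguments of \cite{SV}; see also \cite{Yao}.
We include them for completeness.

\begin{proof}[Proof of Corollary~\ref{main.cor}]
By the theorem and its proof, $A$ has FFRT and is strongly $F$-regular.
In particular, $F^e_*A$ is a direct summand of $F^{e+1}_*A$.
So the proof of Lemma~\ref{local.lem} gives $e_0$ with
$F^e_*A\in\add F^{e_0}_*A$ for all $e$.

(1) Let $J$ be a nonzero two-sided ideal of $D(A)$.
A nonzero element of $J$ of least order commutes with $A$, so it is
multiplication by some $0\neq c\in A$.
Choose $e_1$ such that the map $A\to F^{e_1}_*A$ sending $1$ to $c$ splits, and
put $e=e_0+e_1$.
Applying $F^{e_0}_*$, we see that the identity of $F^{e_0}_*A$ factors through
the endomorphism $a\mapsto ca$ of $F^e_*A$.
As $F^e_*A\in\add F^{e_0}_*A$, the identity of $F^e_*A$ is a finite sum of maps
$\alpha c\beta$ with $\alpha,\beta\in\End_A(F^e_*A)\subset D(A)$.
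Hence $1\in J$.

(2) We may assume that $A$ is complete.
Let $X_1=A,X_2,\dots,X_s$ be the indecomposable summands of the $F^e_*A$, and
let $T$ be the integer matrix whose $(i,j)$ entry is the multiplicity of $X_i$
in $F_*X_j$.
Each $X_j$ has a nonzero map to $A$. By strong $F$-regularity, $A$ is therefore
a summand of $F^e_*X_j$ for large $e$.
Also every $X_i$ occurs in $F^e_*A$ for large $e$.
So some power of $T$ has positive entries.

The ranks of the $X_i$ form a positive left eigenvector of $T$, whose eigenvalue
is the rank $\delta$ of $F_*A$.
By the Perron--Frobenius theorem, $T^e/\delta^e$ converges to the projection
onto the one-dimensional $\delta$-eigenspace, which is a rational matrix.
Let $(t_i)$ be its first column.
The $F$-signature of $A$ is $t_1$, and the Hilbert--Kunz multiplicity of an
$\m$-primary ideal $I$ is $\sum_it_i\length_A(X_i/IX_i)$.
\end{proof}

\end{document}
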